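# The monodromy of rational curves on K3 surfaces and the Severi problem in the primitive class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every genus, monodromy permutes the rational curves in the primitive linear system of a general K3 surface as the full symmetric group. It also permutes the nodes of any two of these curves arbitrarily and independently. We deduce that all Severi varieties of positive dimension in the primitive class of a general K3 surface are irreducible, and that all universal Severi varieties in the primitive class are irreducible. The proof constructs every rational curve near a Type II degeneration from partitions and solutions of Pell equations.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal K_p$ be the moduli stack of primitively polarized K3 surfaces $(S,L)$ with $L^2=2p-2\ge2$. For $0\le g\le p$, let $V_g(S)\subset|L|$ be the Severi variety of integral nodal curves of geometric genus $g$, that is, with $\delta=p-g$ nodes. For general $S$ it is nonempty and smooth of dimension $g$. In their work on the Brill–Noether theory of these curves, Flamini, Knutsen and Pacienza [FKP] stressed that its irreducibility was unknown.

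The set $V_0(S)$ is finite. Its cardinality $N=N_p$ is given by the Yau–Zaslow formula
$$\sum_p N_pq^p=\prod_{n\ge1}(1-q^n)^{-24}.\tag{1}$$
So for $g=0$ the problem is to determine the monodromy as $S$ varies.

**Previous results.**

- For a fixed general surface, irreducibility for small $\delta$ is due to Keilen [Kei], Kemeny [Kem] and Ciliberto–Dedieu [CD3]. The strongest result is that of Bruno and Lelli-Chiesa [BLC]: $\overline{V_g(S)}$ is connected for $g\ge1$, and $V_g(S)$ is irreducible for $g\ge4$. (Appendix D of the preprint arXiv:2603.01538 proposes an induction on $\delta$ for this problem. We have not verified that argument and do not use it.)
- Chen conjectured that the monodromy is transitive on rational curves [C1]. He later conjectured that it is transitive on rational curves with ordered nodes [C3, Conjecture 1.4]. Ciliberto and Dedieu [CD1] proved that the universal Severi varieties are irreducible for $3\le p\le11$, $p\ne10$.
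- The question whether the monodromy is the full symmetric group is raised in [CD2] and [Z]. The answer was known for $p=2$ (Harris [H1]), $p=3$ (Zhan [Z], Saini [Sa]) and $p=4$ (Saini [Sa]).

**New results.** Let $\mathcal K^\circ\subset\mathcal K_p$ be a dense open substack over which all members of $|L|$ are integral, and the rational members are nodal and form a covering of degree $N$.

**Theorem A.** *Let $p\ge2$.*

1. *The group $\pi_1(\mathcal K^\circ)$ acts on the $N$ rational curves in $|L|$ as the full symmetric group.*
2. *Let $R\ne R'$ be two of these curves. The subgroup fixing $R$, $R'$ and every node of $R'$ acts on the $p$ nodes of $R$ as the full symmetric group.*

**Theorem B.** *Let $(S,L)\in\mathcal K_p$ be general. Then $V_g(S)$ is irreducible for every $1\le g\le p$. Moreover, the monodromy over $V_g(S)$ acts on the nodes as the full symmetric group.*

Every component of a universal Severi variety dominates $\mathcal K_p$ [FKPS]. The two theorems therefore settle Conjectures 1.3 and 1.4 of [C3]:

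**Corollary C.** *For all $p\ge2$ and $0\le g\le p$, the universal Severi variety of nodal genus $g$ curves in $|L|$ is irreducible. It remains irreducible when the nodes are ordered.*

The proofs do not use [BLC]. We do not treat the systems $|nL|$ with $n\ge2$.

**Method.** We degenerate $S$ to a union of two conic bundles. Near certain chains of fibres the smoothing has an exact normal form (§4). In this normal form we write down explicit discs, and we glue them into $N$ distinct rational curves (§5). By (1) these are all the rational curves, so we never have to classify limits. The construction remains valid when two chains collide, and the monodromy is read off from these collisions (§§6–7).

Chains of rulings on a union of ruled surfaces come from Chen [C1]. The encoding of multiplicities by partitions is that of Bryan and Leung [BL]. Our Pell discs are relatives of the Chebyshev smoothings of tacnodes of Caporaso and Harris [CH]. The choice of degeneration was suggested by Sen's orientifold limit [Se]. The passage from Theorem A to Theorem B follows the strategy of Harris [H2].

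## 2. Results used

**(F1)** [C2], [Be]. For general $(S,L)$, all rational curves in $|L|$ are nodal, and their number is $N$.

**(F2)** [C3, Theorem 1.1]. For general $(S,L)$ and $g\ge1$, the closure of each component of the locus of integral genus $g$ curves in $|L|$ contains a component of the genus $g-1$ locus. In particular it contains a rational curve.

**(F3)** [Fr, Theorem 5.10]. Let $X=Y_1\cup_EY_2$ be two rational surfaces glued along a smooth anticanonical curve, with $N_{E/Y_1}\otimes N_{E/Y_2}$ trivial. The Kuranishi space of $X$ has a unique component $V$ with smooth general fibre, and $V$ is smooth of dimension 20. The singular fibres of $\mathcal X\to V$ lie over a smooth divisor $V_0=\{t=0\}$. This divisor parametrizes the locally trivial deformations that preserve the normal bundle condition. The other fibres are K3 surfaces. The space $\mathcal X$ is smooth, and $t=x_1x_2$ in local coordinates along the double locus.

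By openness of versality and the local Torelli theorem, the period map is a local isomorphism on $V\setminus V_0$.

**(F4)** [Ko], [Na]. Let $\mathcal N\to T$ be a submersion of complex manifolds. Let $\Gamma$ be a smooth compact curve in a fibre, with normal bundle $\mathsf N$ in that fibre. The space of deformations of $\Gamma$ in the fibres is cut out in the germ $T\times H^0(\mathsf N)$ by $h^1(\mathsf N)$ equations. In particular, in a family of surfaces a $(-1)$-curve deforms uniquely, and a smooth rational curve of square zero has a neighbourhood $\Delta\times\mathbb P^1\times T$. Here $\Delta$ denotes a disc.

**(F5)** [FN]. Suppose a smooth divisor in a complex manifold is a $\mathbb P^1$-bundle, and its normal bundle has degree $-1$ on the fibres. Then it is the exceptional divisor of the blow-up of a manifold along a submanifold.

We also use the standard fact that the nodes of an integral nodal curve on a K3 surface can be smoothed independently. Germs are represented by sufficiently small neighbourhoods. The symbol $\mathbf 1_{\mathcal P}$ is $1$ if $\mathcal P$ holds and $0$ otherwise.

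## 3. The degeneration

### 3.1. The surfaces

Fix an elliptic curve $E$. Choose line bundles $\eta_i\neq\eta_i'$ of degree two, for $i=1,2$. Embed $E$ in $Y_1=\mathbb P^1\times\mathbb P^1$ by $(\eta_1,\eta_1')$. Embed $E$ in a second quadric by $(\eta_2,\eta_2')$, and blow up points $a_1,\dots,a_{16}\in E$ to obtain $Y_2$. Put $X=Y_1\cup_EY_2$.

A *fibre* is a fibre of the first projection $Y_i\to\mathbb P^1$. The fibres of $Y_i$ cut out $|\eta_i|$ on $E$. Let $\iota_i$ be the corresponding involution of $E$.

Identify $\operatorname{Pic}^2E$ with $E$, viewed as a quotient of $\mathbb C$. For $(\varepsilon,a_1,\dots,a_{16})\in\mathbb C^{17}$ take
$$\eta_1=0,\qquad\eta_2=\varepsilon,\qquad\eta_1'=p\varepsilon,\qquad\eta_2'=\tfrac12\sum a_i-(p+1)\varepsilon .$$
Then $2(\eta_1+\eta_1'+\eta_2+\eta_2')\sim\sum a_i$, so (F3) applies.

Let $L_1=\mathcal O(p-1,1)$ on $Y_1$, and let $L_2$ be $p$ times the fibre class on $Y_2$. Since $(p-1)\eta_1+\eta_1'\sim p\eta_2$, these glue to a line bundle $L$ on $X$, with $L^2=2p-2$.

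The class of $L$ in $H^2(X,\mathbb Z)=H^2(\mathcal X,\mathbb Z)$ is primitive on the smooth fibres. Indeed, the two fibre classes have the same degree on $E$. They therefore lift to a class in $H^2(X,\mathbb Z)$, and this class has product $1$ with $L$.

Replacing $(\eta_1',\eta_2')$ by $(\eta_1'+\tau,\eta_2'-\tau)$ gives an arc in $V_0$, which we call the *slice*.

Let $f$ be the image of the class of $L$ in the line bundle on $V$ with fibres $H^2(\mathcal O_{X_b})$. Its derivative along the slice is nonzero. Otherwise $L$ would extend to first order, by the exponential sequence, whereas $L_1|_E-L_2|_E=\tau$. Hence
$$B=\{f=0\},\qquad B_0=B\cap V_0$$
are smooth. The locus in $V_0$ where $L_1$ and $L_2$ agree on the double curve is a smooth hypersurface containing $B_0$, so it equals $B_0$.

Off $V_0$, the hypersurface $B$ is the locus where $L$ has type $(1,1)$. Thus $\operatorname{Pic}X_b=\mathbb ZL$ for very general $b\in B$. We shall see that $L$ is effective there, hence ample.

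Let $B^\circ\subset B$ be the open set where $(X_b,L)\in\mathcal K^\circ$. Its complement lies in a countable union of locally closed analytic subsets of positive codimension. So $B^\circ$ is connected, and every loop can be perturbed into it.

### 3.2. Chains and configurations

The involutions $\iota_1,\iota_2$ generate a dihedral group. Call $X$ *generic* if $\varepsilon$ is not torsion and the $a_i$ lie in distinct orbits, none of which contains a fixed point of $\iota_1$ or $\iota_2$. The generic parameters form the complement of countably many hyperplanes in $\mathbb C^{17}$, which is connected.

The fibres through the points of one orbit form a *chain*. A generic $X$ has 24 special chains.

- There are 16 **full chains** $(F_j)_{j\in\mathbb Z}$, in which $F_0\subset Y_2$ is reducible. Here $F_k\subset Y_1$ exactly when $k$ is odd. A full chain can be numbered in either direction.
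- There are 8 **half-chains** $H=(F_j)_{j\ge0}$, in which $F_0$ is tangent to $E$. Put $I(H)=\{k\ge1:F_k\subset Y_1\}$. For four half-chains this is the set of odd positive integers. For the other four it is the set of even positive integers.

Write $z_{j+1/2}=F_j\cap F_{j+1}\in E$.

A *Maya diagram* is a sequence $o_k\in\{0,1\}$, indexed by the odd integers, such that the numbers $l_k=o_k-\mathbf 1_{k<0}$ are almost all zero and have sum zero. A position $k$ is a *particle* if $o_k=1$ and a *hole* if $o_k=0$.

Maya diagrams correspond bijectively to partitions. The size of the partition is $\frac12\sum kl_k$. This is also the number of pairs $k<k'$ with $k$ a hole and $k'$ a particle. The empty partition corresponds to $o_k=\mathbf 1_{k<0}$.

A **configuration** $\lambda$ consists of a Maya diagram on each full chain and integers $d_k\ge0$, $k\in I(H)$, on each half-chain $H$. On a half-chain put $l_k=2d_k$. We require that the sizes $\frac12\sum kl_k$ of the 24 chains add up to $p$. Define
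$$\mu(\lambda)=\prod_H\prod_{k\in I(H)}(d_k+1).$$
The generating function of these weights is $\prod(1-q^n)^{-16}\prod(1-q^k)^{-8}$. Hence
$$\sum_\lambda\mu(\lambda)=N.\tag{2}$$

Let $D_\lambda$ be the divisor on $E$ with multiplicity $\sum_{k>j}l_k$ at the point $z_{j+1/2}$ of each special chain. It is effective and is a sum of $p$ members of $|\eta_2|$. So it is cut out by $p$ fibres of $Y_2$.

Since $H^0(Y_1,L_1)\cong H^0(E,L_1|_E)$, it is also cut out by a unique curve in $|L_1|$. That curve is a section $\Gamma_\lambda$ plus fibres. As $L_1$ has degree one on fibres, $\Gamma_\lambda\cdot E$ is what remains of $D_\lambda$ after removing as many members of $|\eta_1|$ as possible.

The two curves together form a divisor $R_\lambda\in|L|$. On a generic $X$, it determines $\lambda$.

### 3.3. Collisions

Choose a full chain $C$ with a numbering, a half-chain $H$, and $r\ge0$ such that the fibre $F_r$ of $H$ lies in $Y_2$. Move the point $a_i$ on $C$ until
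$$z_{1/2}(C)=z_{r+1/2}(H),$$
keeping the other parameters very general. We call the resulting $X$ a **collision**. The $j$-th fibre of $C$ becomes the fibre $F_{|r+j|}$ of $H$, and $F_r$ is now reducible.

The *state* of $k\in I(H)$ in a configuration is the pair $(o_{-r-k},o_{-r+k})$ taken from the diagram on $C$. A **switch at $k$** exchanges
$$\text{state }(1,0),\ d_k=n\qquad\longleftrightarrow\qquad\text{state }(0,1),\ d_k=n-1\qquad(n\ge1).$$
It preserves the total size. Configurations related by switches are called *linked*.

At the collision we define $D_\lambda$ as a limit, and then define $\Gamma_\lambda$ and $R_\lambda$ as before. The drop in multiplicity across $F_k$ is $2d_k+l_{-r+k}-l_{-r-k}$, where the $l$'s are those of $C$. A switch does not change this number. So linked configurations have the same $\Gamma_\lambda$ at the collision.

For generic $X$, each configuration is by convention linked only to itself.

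## 4. A normal form along a chain

Let $X$ be generic or a collision. Fix $M>r+2p+1$, taking $r=0$ in this inequality if $X$ is generic. Consider the fibres $F_j$, $|j|\le M$, of one special chain of $X$. The two colliding chains count as a single half-chain.

On each end fibre choose a circle separating its two points on $E$. Near this circle, $\mathcal X$ is a product $\Delta\times(\text{annulus})\times V$ extending the ruling of $X$. To see this, extend the two coordinates from $X$ to a Stein neighbourhood.

Discard the outer half of the end fibre and glue in $\Delta\times(\text{disc})\times V$ instead. We obtain a manifold germ $\mathcal U\to V$ along a compact chain. Away from the inserted parts it is an open subset of $\mathcal X$. Let $\mathcal D\subset\mathcal U$ be the divisor formed by the centres of the inserted discs. The divisor of $t$ is $\sum\mathcal Y_j$, where $\mathcal Y_j$ is the component containing $F_j$.

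**Lemma 1.** *The pair $(\mathcal U,\mathcal D)$ has the following form, where $\mathcal D$ also denotes its own images and strict transforms.*

1. *For a full chain, start from $\Delta_\zeta\times\mathbb P^1_u\times V$ with $\mathcal D=\{u=0,\infty\}$. Blow up $\{\zeta=u=0\}$. Then blow up $\mathcal D\cap\{t=0\}$, $M$ times in succession.*
2. *For a half-chain, start from $\Delta_Z\times\mathbb P^1_y\times V$ with $\mathcal D=\{e=0\}$, where $e=y^2-Z$. Blow up $\mathcal D\cap\{t=0\}$, $M$ times in succession. For the colliding chain, insert after the $r$-th step the blow-up of a section $\{y=m(b)\}$ of $\mathcal D\to V$, where $m$ is holomorphic and $m(0)=0$.*

*Proof.* By (F4), an end component $\mathcal Y_j$ with irreducible fibre is a $\mathbb P^1$-bundle. Its normal bundle has degree $-1$ on the fibres, because $\sum\mathcal Y_j$ is principal. The divisor $\mathcal D$ and the adjacent component meet it in disjoint sections. Contract it by (F5). The images of $\mathcal D$ and of the adjacent component are smooth and meet transversally along the centre, so we can repeat.

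When the end component contains the reducible fibre, take the component of that fibre on the side of $z_{1/2}(C)$. It is a $(-1)$-curve in the locus where the family is smooth over $V$, and it meets $\mathcal D$ transversally once. By (F4) and (F5) it deforms over $V$ and contracts to a section of $\mathcal D$. For a full chain, do this last.

In the end only $F_0$ remains, as a smooth rational curve of square zero in a smooth family. By (F4) the germ is $\Delta\times\mathbb P^1\times V$. The divisor $\mathcal D$ is either two disjoint sections, or a smooth bisection tangent to the central fibre. In the first case the coordinates in (1) are immediate. In the second, complete the square and take the discriminant as the coordinate $Z$. ∎

For $t\ne0$, the fibre of $\mathcal U$ is therefore $\Delta\times\mathbb P^1$ blown up in at most one point.

Let $F_k\subset Y_1$ with $0<|k|<M$. The base coordinate on $\mathcal Y_k$ is $\zeta$ or $y$. A fibre coordinate is, in the three cases of Lemma 1,
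$$\xi_k=\frac{u}{t^k\zeta^{\mathbf 1_{k>0}}},\qquad\xi_k=\frac e{t^k},\qquad\xi_k=\frac{e}{t^k(y-m)^{\mathbf 1_{k>r}}}.$$
It is $\infty$ along $\mathcal Y_{k-1}$ and $0$ along $\mathcal Y_{k+1}$.

In the colliding case, consider a point of $V_0$ with $m\ne0$. On $\mathcal Y_k$:

- the fibre $y=0$ is the $k$-th fibre of $H$;
- the fibre $y=m$ is fibre number $-r+k$ of $C$;
- the fibre $y=-m$ is fibre number $-r-k$ of $C$, with its ends reversed.

Thus $m$ measures the displacement of $C$ from $H$ in a local coordinate on $E$. It vanishes on the slice and has nonzero derivative when $a_i$ moves. We may therefore write $V=B\times\Delta_\tau$, so that the slice is $\{0\}\times\Delta_\tau$ and $t,m$ are pulled back from part of a coordinate system on $B$. For generic $X$, omit $m$ and all conditions on it, here and below.

The divisor of $\xi_k$ on $\Gamma_\lambda$ is the part of $D_\lambda$ on $\mathcal Y_k\cap\mathcal Y_{k+1}$ minus the part on $\mathcal Y_{k-1}\cap\mathcal Y_k$. Hence, over $B_0$, in the base coordinate on $\mathcal Y_k$,
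$$\operatorname{div}\big(u/t^k\big|_{\Gamma_\lambda}\big)=(1-o_k)[0],\tag{3}$$
$$\operatorname{div}\big(e/t^k\big|_{\Gamma_\lambda}\big)=-2d_k[0]+(1-o_{-r+k})[m]-(1-o_{-r-k})[-m].\tag{4}$$
On a half-chain not involved in a collision, we declare every state to be $(1,1)$. Then (4) holds there too.

## 5. Construction of all the rational curves

Fix a class $\Lambda$ of linked configurations. Let $\Gamma\subset Y_1$ be their common section.

### 5.1. Caps

We attach a *cap* to $\Gamma$ at each fibre $F_k\subset Y_1$, $0<|k|<M$, of each special chain. A cap is a set of formulas in two variables $w,h$ and a parameter $\kappa$.

**Section caps.** On a full chain put
$$\zeta=w,\qquad u/t^k=\kappa\,w^{1-o_k}\exp(wh).\tag{5}$$

**Pell caps.** On a half-chain there is a second parameter $\gamma$. Introduce a square root $\theta$ of $w^2-c$, and put $s=w+\theta$. The following table defines $n,c,\varphi,\psi,\Theta$.

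| kind | state | $n$ | $c$ | $\varphi$ | $\psi$ | $\Theta$ |
|---|---|---|---|---|---|---|
| P0 | $(1,1)$ | $d_k+1$ | $\gamma$ | $s^n$ | $\gamma^n$ | $1$ |
| P1 | $(1,0)$, resp. $(0,1)$ | $d_k$, resp. $d_k+1$ | $\gamma(\gamma+2m)$ | $s^n(s-\gamma)$ | $\gamma^{n+1}(\gamma+2m)^n$ | $2(\gamma+m-w)$ |
| P2 | $(0,0)$ | $d_k+1$ | $\gamma$ | $s^n(\theta+m)$ | $\gamma^n$ | $m^2+c-w^2$ |

These data depend only on $\Lambda$. Write $\varphi\exp(\theta h)=P+\theta Q$, with $P$ and $Q$ holomorphic in $w,h,\gamma,m$. Since $(w+\theta)(w-\theta)=c$, taking norms gives the Pell equation
$$P^2-(w^2-c)Q^2=\psi\,\Theta.\tag{6}$$
The cap is
$$y=P/Q,\qquad e/t^k=\kappa\,\Theta/Q^2.\tag{7}$$

If $\psi=0$, then $c=0$ and $\varphi$ vanishes for $\theta=-w$. Hence $y=w$ and $Q=\varphi|_{\theta=w}\exp(wh)/(2w)$. The divisor of $\Theta/Q^2$ is then
$$\begin{array}{ll}
-2(n-1)[0]&\text{for P0},\\
-2n[0]+[m]&\text{for P1 with }\gamma=0,\\
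-2(n-1)[0]-[-m]&\text{for P1 with }\gamma=-2m,\ n\ge1,\\
-2(n-1)[0]+[m]-[-m]&\text{for P2}.
\end{array}\tag{8}$$
These are exactly the divisors (4) for the states $(1,1)$, $(1,0)$, $(0,1)$, $(0,0)$.

**The extra cap.** The section $\Gamma$ meets $E$ on a tangent fibre in just one situation: on the colliding chain, when $F_0\subset Y_1$ and $o_{-r}=0$. The intersection is then transverse, and we add the cap
$$Z=w,\qquad y=m+(w-m^2)(\kappa+wh).\tag{9}$$

### 5.2. Gluing

Index the Pell caps by $i=1,\dots,a$, and let $k_i$ be the position of the $i$-th.

**Proposition 2.** *There are units $\kappa_i$ on the germ $(B\times\mathbb C^a,0)$ such that*
$$W_\Lambda=\{(b,\gamma):\ \psi_i(\gamma_i,m)=\kappa_i(b,\gamma)\,t^{k_i}\text{ for all }i\}\tag{10}$$
*is finite over $B$ and has the following properties.*

1. *Outside a nowhere dense analytic subset, $W_\Lambda$ parametrizes rational curves of class $L$ on the surfaces $X_b$. These curves contain the discs (5), (7), (9), with $h$ a holomorphic function of $w$ and of the point of $W_\Lambda$.*
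2. *Near a point of $B_0$ with $m\ne0$, exactly $\mu(\lambda)$ sheets tend to $R_\lambda$ for each $\lambda\in\Lambda$, and there are no other sheets.*
3. *Over $B^\circ$ minus a proper analytic subset, $\bigsqcup_\Lambda W_\Lambda$ is the covering formed by all the rational curves in $|L|$.*

*Proof.* **Step 1: an auxiliary family.** Put $b=0$ and $\gamma=0$. By (3), (4) and (8), each cap describes $\Gamma$ on a small disc $|w|<2\rho$, for a suitable value $\kappa^0$ and a holomorphic function $h^0(w)$. We have $\kappa^0\ne0$ except possibly in (9).

Let $A$ be the total number of caps. Let $T$ be the germ at $(0,\kappa^0,0)$ of $V\times\mathbb C^A_\kappa\times\mathbb C^a_\gamma$. We do not yet impose (10).

Take a thin neighbourhood in $\mathcal X\times_VT$ of $\Gamma$ minus the discs $|w|\le\rho$. For each cap, take a thin neighbourhood of the graph of $h^0$ in $\mathbb C^2_{w,h}\times T$. Over the annulus $\rho<|w|<2\rho$, the formulas of the cap give a biholomorphism over $T$ between these neighbourhoods. Gluing yields a submersion $\mathcal N\to T$ whose central fibre $\mathcal N_0$ contains a copy of $\Gamma$.

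The formulas extend to a holomorphic map $\mathcal N_0\to Y_1$ which is the identity on $\Gamma$. At the centre of a cap, its normal derivative vanishes to order one more than the local intersection number of $\Gamma$ with $E$. Every point of $\Gamma\cap E$ is the centre of a cap. So the normal bundle of $\Gamma$ in $\mathcal N_0$ has degree
$$\Gamma^2-\Gamma\cdot E-A=-2-A.$$
By (F4), the deformations of $\Gamma$ form a subspace $\Sigma\subset T$ defined by $A+1$ equations.

Let $T'\subset T$ be the $(A+1)$-dimensional submanifold on which only $\tau$ and the $\kappa$'s vary. We claim that $\Sigma\cap T'$ is a reduced point.

Over $T'$ we have $t=m=\gamma=0$, so $\mathcal N$ still maps to the family of surfaces $Y_1$. A tangent vector to $\Sigma\cap T'$ thus gives a first-order deformation of $\Gamma$ in that family. The points $z_{j+1/2}$ do not move along the slice. By the cap formulas, the deformation therefore cuts a constant divisor on $E$.

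The class of this divisor is $\eta_1'+\tau$ plus a multiple of $\eta_1$. So the $\tau$-component of the tangent vector vanishes. The deformation is then a section of $N_{\Gamma/Y_1}(-E)=\mathcal O(-2)$, and hence is zero. Finally, the $\kappa$'s are leading coefficients of the curve in $Y_1$, so their components vanish too. This proves the claim.

By the implicit function theorem, $\Sigma$ is the graph of holomorphic functions $\tau(b,\gamma)$ and $\kappa(b,\gamma)$ on $B\times\mathbb C^a$. Use these functions to define $W=W_\Lambda$ by (10). It is finite and flat over $B$ of degree $\prod\deg\psi_i$. Each of its components maps onto $B$.

**Step 2: the discs close up.** Consider a point of $W$ where $t\ne0$ and every $\Theta$ has only simple zeros. Such points are dense, because every component of $W$ contains points with $t=0$ and $m\ne0$, and there all $c$ vanish.

On the annulus of a Pell cap, (6), (7) and (10) give
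$$Z=y^2-e=w^2-c.$$
By (6), $P$ and $Q$ have no common zero. So the annulus bounds the holomorphic disc $w\mapsto(w^2-c,P/Q)$ in $\Delta\times\mathbb P^1$.

This disc meets $\{e=0\}$ only at the zeros of $\Theta$, and it does so transversally. At such a zero, $w^2-c=m^2$ and $\varphi$ vanishes for $\theta=-m$. Hence $(Z,y)=(m^2,m)$, which is the blown-up point. The lift of the disc to $\mathcal U$ therefore misses $\mathcal D$. The same is immediate for (5) and (9).

On an inserted part of $\mathcal U$, the reciprocal of the disc coordinate is holomorphic off $\mathcal D$. The boundaries of our discs lie outside the inserted parts. By the maximum principle, the discs do not enter those parts at all. They thus lie in $\mathcal X$, and we obtain a holomorphic map $\mathbb P^1\to X_{(b,\tau)}$.

**Step 3: the limit and the class.** Let $\omega\in W$ be a point with $t=0$ and $m\ne0$, and let $X'$ be the corresponding singular surface. All the $\psi_i$ vanish at $\omega$. The choices $\gamma=0$ or $\gamma=-2m$ at the P1 caps select one configuration $\lambda\in\Lambda$. By (5), (8) and (9), the deformed curve in $\mathcal N$ maps onto a section $\Gamma'\subset X'$ that meets the double curve as prescribed for $\Gamma_\lambda$.

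Take an arc in $W$ through $\omega$ whose other points are as in Step 2, and let $\nu$ be the order of $t$ on it. On each cap the maps converge away from $w=0,\pm m$. Near these values, $Z$ is close to $0$ or $m^2$, or $\zeta$ is close to $0$. So the curves accumulate only on $\Gamma'$ and on the chains.

By the Remmert–Stein theorem, their union has analytic closure $\mathcal R$ in the threefold over the arc. The limit cycle is $\Gamma'$ plus components of fibres $F_j$ of the special chains. Only indices $|j|<M$ occur, because the discs avoid the inserted parts.

The threefold has transverse $A_{\nu-1}$ singularities, so $\nu\mathcal R$ is Cartier. The two halves of the limit cycle therefore cut the same divisor on the double curve. Given $\Gamma'$, this condition determines all the multiplicities. One works inward from the end of each half-chain and from both ends of each full chain. The two components of a reducible fibre are determined from the two sides.

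The multiplicities are thus those of $R_\lambda$, and the two halves have classes $L_1$ and $L_2$. Hence $X'$ lies over $B_0$, the limit is $R_\lambda$, and $\mathcal O(\nu\mathcal R)|_{X'}\cong L^\nu$. The threefold retracts onto $X'$, so the curves along the arc have class $L$.

Every component of $W$ contains such an arc, and the class is locally constant. So all our curves have class $L$. In particular they lie over $B$, which means that $\tau=0$ on $W$. Since $L$ is primitive, the maps from $\mathbb P^1$ are birational onto their images. This proves assertion 1.

**Step 4: counting.** Near $\omega$, a change of the coordinates $\gamma_i$ turns (10) into
$$\tilde\gamma_i^{\,d_{k_i}+1}=t^{k_i}.$$
This gives $\mu(\lambda)$ distinct points over each nearby $b$ with $t\ne0$.

They give distinct curves. Indeed, each curve has a single sheet near the annuli of $\Gamma'$, so it determines its discs. On a Pell disc, $-c$ is the unique critical value of $Z$. Near $\omega$, the value $c$ determines $\gamma$. This proves assertion 2.

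Different configurations have different limits. By (2) of §3.2 we have found $N$ distinct rational curves, and by (F1) there are no others. We thus have a map between two coverings of a connected base which is bijective on one fibre. This proves assertion 3. ∎

## 6. Proof of Theorem A(1)

Let $G$ be the monodromy group acting on the rational curves. Call two curves equivalent if they are equal or if their transposition lies in $G$. This is a $G$-invariant equivalence relation. Call its classes *blocks*. We must show that there is only one block.

Near a generic $X$, every rational curve has a *type* $\lambda$, characterized by its limit $R_\lambda$. Monodromy in $B$ preserves types, by Proposition 2.

Suppose that $X'$ is generic and close to $X$, where $X$ is generic or a collision. Near the point corresponding to $X'$, the family over $B$ is induced from the corresponding family for $X'$. This respects limits, and hence types. So a statement such as "all curves of the following types lie in one block" is locally constant on the set of generic parameters. That set is connected, so the statement holds everywhere or nowhere.

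Fix a half-chain $H_0$ with $1\in I(H_0)$. Let $\lambda_*$ be the configuration with $d_1=p$ on $H_0$. For a full chain $C$, let $\lambda_*(C)$ have $d_1=p-1$ on $H_0$ and the partition of $1$ on $C$.

**Lemma 3.** *The $2p+1$ curves of types $\lambda_*$ and $\lambda_*(C)$ lie in one block.*

*Proof.* Collide $C$ with $H_0$, with $r=0$. The two types form one class $\Lambda_*$. All equations (10) but one have $\psi_i=\gamma_i$, and they can be solved for $\gamma_i$. The remaining equation can be solved for $t$:
$$t=v\,\gamma^{p+1}(\gamma+2m)^p,\qquad v\text{ a unit}.$$
So $W_{\Lambda_*}$ is smooth with coordinates $(\gamma,m,b')$, where $(t,m,b')$ are coordinates on $B$.

Away from $t=0$, the equation $\partial t/\partial\gamma=0$ reads
$$(2p+1)\gamma+(2p+2)m+\gamma(\gamma+2m)\,v_\gamma/v=0.$$
Hence the only branching there is a single simple ramification, over a hypersurface
$$\mathcal H=\{t=(\text{unit})\cdot m^{2p+1}\}.$$

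We claim that every other $W_\Lambda$ is unramified over the points of $\mathcal H$ with small $m\ne0$.

A P1 cap satisfies $nk\le p$, and the case $(k,n)=(1,p)$ occurs only for $\Lambda_*$. For the other classes, therefore, $2n+1<(2p+1)k$. Over $\mathcal H$ this gives
$$|\gamma|^{n+1}|\gamma+2m|^n=o(|m|^{2n+1}).$$
So $\gamma/m$ is close to $0$, or else $n\ge1$ and $\gamma/m$ is close to $-2$. In both cases
$$\frac{\partial\log\psi}{\partial\gamma}=\frac{n+1}\gamma+\frac n{\gamma+2m}$$
tends to infinity as $m\to0$. For P0 and P2 caps this derivative is $n/\gamma$, which also tends to infinity. The derivatives of the $\log\kappa_i$ are bounded. The Jacobian of the functions $\log\psi_i-\log\kappa_i$ with respect to the $\gamma$'s is therefore invertible. This proves the claim.

A small loop around $\mathcal H$ thus acts on all $N$ curves as a single transposition.

Now fix small $m\ne0$ and $b'$, and restrict $W_{\Lambda_*}$ to the $t$-disc. This cover is connected, because its boundary monodromy is the same as for $m=0$, namely a $(2p+1)$-cycle. It has two branch points. The monodromy at $t=0$ has cycles of lengths $p+1$ and $p$, so the transposition must join these two cycles. The lengths are coprime. Conjugating by powers of the monodromy at $t=0$ therefore gives every transposition between the two cycles. ∎

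Let $\mathfrak B$ be the block containing the curves of type $\lambda_*$. At any collision, the class linked to $\lambda_*$ is either $\{\lambda_*\}$ or $\{\lambda_*,\lambda_*(C)\}$. The monodromy in $B$ permutes the curves of this class, and they all lie in $\mathfrak B$. Consequently, **the monodromy at every collision preserves $\mathfrak B$.**

**Lemma 4.** *Suppose that, at some collision, $\lambda$ admits a switch at $k$. Then the monodromy at that collision carries each curve of type $\lambda$ to a curve whose type is linked to $\lambda$ and has the other state at $k$.*

*Proof.* Let $W'$ be the component of $W_\Lambda$ containing the given curve. The cap at $k$ is of kind P1 with $n\ge1$, so
$$\gamma^{n+1}(\gamma+2m)^n=\kappa t^k$$
on $W'$. Each of $\gamma$ and $\gamma+2m$ vanishes at the origin of $W'$, and hence on a hypersurface of $W'$. Both hypersurfaces lie over $B_0$. They are finite over $B_0$ and have the same dimension, so both map onto it.

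Near a generic $X'$, therefore, $W'$ has sheets in both states at $k$. The monodromy is transitive on the sheets of $W'$. ∎

Let $\mathcal T$ be either the set of types of curves in $\mathfrak B$, or the set of types of curves outside $\mathfrak B$. Both sets are independent of the generic parameter.

Reversing the numbering of a full chain replaces $o_k$ by $1-o_{-k}$. Using both numberings, the centre $-r$ of a collision can be replaced by any integer $q$ such that $q+k$ is odd for $k\in I(H)$. The switches then follow the same rule as before, with states $(o_{q-k},o_{q+k})$. Lemma 4 gives the following property.

> If $\lambda\in\mathcal T$ admits a switch at $k$ for $(C,H,q)$, then $\mathcal T$ contains a configuration obtained from $\lambda$ by that switch, possibly together with other switches for the same $(C,H,q)$.

We use this property in two ways.

**Absorption.** Suppose $d_k\ge1$ on $H$. Let $i$ be the lowest hole of a full chain $C$, and put $q=i-k$. Then $k$ can be switched. All positions below $q$ are particles, so every available switch transfers size from $H$ to $C$.

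**Emission.** Suppose that all the $d_k$ vanish and $C$ has positive size. Let $i$ be its lowest hole and $i+2k$ the first particle above it. Put $q=i+k$ and choose $H$ with $k\in I(H)$. Indices $k'<k$ have state $(0,0)$. Indices $k'>k$ have $o_{q-k'}=1$ and $d_{k'}=0$. So only $k$ can be switched. The switch lowers the size of $C$ by $k$ and sets $d_k=1$.

Assume that $\mathcal T$ is nonempty. Repeated absorption and emission move the whole size $p$ onto one full chain $C_1$.

Now alternately emit from $C_1$ and absorb into a second full chain $C_2$. At each absorption only one $d_k$ is nonzero. Its only effect on $C_2$ is to move the particle at $i-2k$ to the lowest hole $i$. The final diagram on $C_2$ therefore has particles exactly at the odd positions $\le1$ other than $1-2p$, and all other chains are empty.

Thus every nonempty $\mathcal T$ contains this one configuration. It has $\mu=1$, so exactly one curve has this type. That curve cannot lie both in $\mathfrak B$ and outside it. Since $\mathfrak B\ne\emptyset$, no curve lies outside $\mathfrak B$. Hence $G$ is the full symmetric group. ∎

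## 7. Proof of Theorem A(2)

We first locate the nodes coming from a full chain. Let $k<k'$ be a hole and a particle. The two discs (5) meet where
$$\kappa\,w\exp(wh(w))=\kappa'\,t^{k'-k}\exp(wh'(w)).$$
This equation has a unique small solution $w$. It is holomorphic on $W_\Lambda$ and nonzero for $t\ne0$. A full chain of size $\ell$ therefore contributes $\ell$ nodes, each of which is single-valued on $W_\Lambda$.

**Lemma 5.** *For each $1\le n\le p$ there are curves $R\ne R'$ and a group of monodromy transformations that fixes $R$, $R'$, every node of $R'$ and $p-n$ nodes of $R$, and is transitive on the other $n$ nodes of $R$.*

*Proof.* Collide $C_1$ with $H_0$, with $r=0$. Let $R'$ have a type supported on $C_2$. Its space (10) is isomorphic to $B$, so $R'$ and all its $p$ nodes are single-valued on $B$.

Let $R$ have a type with $d_1=n$ on $H_0$ and a partition of $p-n$ on $C_2$. As in Lemma 3, its space $W$ is smooth, with coordinates $\alpha=\gamma$, $\beta=\gamma+2m$ and $b'$. Loops in $W$ fix $R$ and the $p-n$ nodes coming from $C_2$.

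On the Pell disc at $k=1$ we have $Z=w^2-c$, with $c=\alpha\beta$. Only one value of $w$ maps to the blown-up point. So two distinct points $\pm w$ have the same image exactly when
$$\Phi=\frac{P(w)Q(-w)-P(-w)Q(w)}{w}$$
vanishes. The function $\Phi$ is holomorphic in $x=w^2$ and on $W$. At $\alpha=\beta=0$ it is a unit times $x^n$. So it is a unit times a Weierstrass polynomial of degree $n$ in $x$. We show that this polynomial is irreducible.

Set $b'=0$, and give $x,\alpha,\beta$ the weights $2,1,1$. The factor $\exp(\theta h)$ affects only terms of higher weight. The initial form of $\Phi$ can therefore be computed from $\varphi(s)=s^n(s-\alpha)$ alone. Put $\bar s=w-\theta$. Up to a nonzero constant, the initial form is
$$\frac{s^{2n}(s^2-\alpha^2)-\bar s^{2n}(\bar s^2-\alpha^2)}{s^2-\bar s^2}
=c^n\Big(U_n(\chi)-\frac\alpha\beta\,U_{n-1}(\chi)\Big),\qquad\chi=\frac{2x}c-1,$$
where the $U_n$ are the Chebyshev polynomials of the second kind.

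The polynomials $U_n$ and $U_{n-1}$ are coprime, so $\beta U_n(\chi)-\alpha U_{n-1}(\chi)$ is irreducible. Hence the initial form is irreducible after inverting $\alpha$ and $\beta$. Its coefficient of $x^n$ is a nonzero constant, so it is irreducible in $\mathbb C[x,\alpha,\beta]$. It is not a multiple of $x$.

A factorization of the Weierstrass polynomial would factor this initial form. So the Weierstrass polynomial is irreducible. Its $n$ roots are generically distinct and nonzero, and loops in $W$ permute them transitively. They give the other $n$ nodes of $R$. ∎

By Theorem A(1), all ordered pairs of distinct curves are conjugate. So the permutation group in Theorem A(2) contains, for every $n$, a subgroup that fixes $p-n$ nodes and is transitive on the rest. The cases $n=p$ and $n=p-1$ show that it is doubly transitive. The case $n=2$ gives a transposition. It is therefore the full symmetric group. ∎

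## 8. Proof of Theorem B

The following lemma adapts the degeneration argument of [C3].

**Lemma 6.** *For general $(S,L)$, the closure of each component of $V_1(S)$ contains at least two distinct rational curves.*

*Proof.* As in [BL] and [C3], specialize over a curve to an elliptic K3 surface with a section $O$, fibre class $F$ and 24 nodal fibres, so that $L$ becomes $O+pF$. Every member of $|O+pF|$ is the union of $O$ and $p$ fibres.

After a base change, the chosen component of $V_1$ sweeps out a surface in the relative linear system. Let $\mathcal Z$ be the normalization of its closure. The $j$-invariant of the normalized curves is a rational function $J$ on $\mathcal Z$.

Let $Z_0$ be any component of the special fibre of $\mathcal Z$. It maps finitely to $|O+pF|$, so its general member contains a varying smooth fibre. The limiting stable map of genus one has a component dominating that fibre. This component is a smooth elliptic curve isogenous to the fibre, and all other components are rational. In particular the other fibres in the member are nodal and do not vary.

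It follows that $J$ has no pole along $Z_0$. It also follows that $J|_{Z_0}$ has a pole wherever the varying fibre becomes nodal. These poles have 24 distinct images in $|O+pF|$.

Since $\mathcal Z$ is normal, these points lie on the polar divisor of $J$, which has no component in the special fibre. So they are limits of poles of $J$ on the general fibre. Those poles correspond to rational curves, and they have at least 24 distinct limits. ∎

Let $1\le g\le p$. Let $\widetilde V_g(S)\to V_g(S)$ be the covering obtained by ordering the $\delta$ nodes. We must show that $\widetilde V_g(S)$ is irreducible. After shrinking $\mathcal K^\circ$, its components form a local system of finite sets.

Consider pairs $(R,\mathbf n)$, where $R\in|L|$ is rational and $\mathbf n$ is an ordered $\delta$-tuple of distinct nodes of $R$. Smoothing the other $g$ nodes gives a connected family, and so determines a component $[R,\mathbf n]$ of $\widetilde V_g(S)$. The map $(R,\mathbf n)\mapsto[R,\mathbf n]$ is equivariant under monodromy. It is surjective by (F2).

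Each component of $V_1(S)$ lies in the closure of a component of $V_g(S)$, again by smoothing nodes. So Lemma 6 gives an equality
$$[R,\mathbf n]=[R',\mathbf n']\qquad\text{with }R\ne R'.$$

By Theorem A(2), monodromy can change $\mathbf n$ arbitrarily while fixing $R$ and $(R',\mathbf n')$. Hence $[R,\mathbf n]$ does not depend on $\mathbf n$. By transitivity, the same holds for every rational curve.

By double transitivity, the equality $[R]=[R']$ now holds for every pair of rational curves. So $\widetilde V_g(S)$ has exactly one component. ∎
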